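\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Compositions of quadratic forms]
{A lower bound for compositions of quadratic forms
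in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is an absolute constant $c>0$ such that, for large
$n$, a composition of two nonsingular quadratic forms of dimension $n$
has dimension at least $(2+c)n$. This holds over every field, including
fields of characteristic $2$. The topological obstructions to
sums-of-squares formulas, and their motivic and $K$-theoretic versions,
all vanish from dimension $2n-1$ on.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a field of characteristic not $2$, and let $N_F(n)$ be the
least $N$ for which there is an identity
\begin{equation}\label{eq:sos}
(x_1^2+\cdots+x_n^2)(y_1^2+\cdots+y_n^2)=z_1^2+\cdots+z_N^2
\end{equation}
in which the $z_i$ are bilinear forms in $x$ and $y$ over $F$. The
problem of determining $N_F(n)$ goes back to Hurwitz \cite{Hurwitz};
see \cite{Shapiro} for its history. In this paper we prove a lower
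bound for $N_F(n)$, valid over all fields, which lies beyond the range
of the topological obstructions.

In characteristic $0$, an identity \eqref{eq:sos} yields a nonsingular
bilinear map $\R^n\times\R^n\to\R^N$, by an observation of K.\,Y.~Lam
and T.\,Y.~Lam; see \cite[Ch.\,14]{Shapiro}. Thus the conditions of
Hopf \cite{Hopf} and Stiefel \cite{Stiefel} apply, and the
non-immersion theorems of James \cite{James} and Davis \cite{Davis}
give $N_F(n)\ge(2-o(1))n$. (In odd characteristic, conditions of this
kind were obtained by Shapiro--Szyjewski \cite{SS}, Dugger--Isaksen
\cite{DI1,DI2,DI3} and Xie \cite{Xie}, using Chow groups, motivic
cohomology, algebraic $K$-theory, \'etale homotopy and Hermitian
$K$-theory.) None of these conditions can exclude $N=2n-1$, because
multiplication of polynomials is a nonsingular map
$\R^n\times\R^n\to\R^{2n-1}$. As far as we know, $(2-o(1))n$ is the
best asymptotic lower bound in the literature for formulas over a
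field; see the discussions in \cite{HWY} and \cite[\S1.1]{RZ}.

Our main theorem improves the constant $2$.

\begin{theorem}\label{thm:sos}
There are absolute constants $c>0$ and $n_0$ such that
\[
N_F(n)\ \ge\ (2+c)\,n
\]
for all $n\ge n_0$ and all fields $F$ of characteristic not $2$.
\end{theorem}

For comparison, Hrube\v s, Wigderson and Yehudayoff \cite{HWY2} proved
that $N\ge\Omega(n^{6/5})$ if the $z_i$ have coefficients in $\Z$.
Their proof is combinatorial and does not apply to fields. In the other
direction, Hrube\v s \cite{Hrubes} showed that $N_F(n)=O(n^{1.62})$
over $\C$ and in positive characteristic, and the exponent has since
been lowered to $\sqrt2+o(1)$ in \cite[Thm.\,35]{Ring}. The number
$N_F(n)$ does depend on $F$: Zhang and Zhu \cite{ZZ} found that
$N_\C(12)\le18<N_\R(12)$.

Theorem \ref{thm:sos} is a special case of a statement which makes
sense in characteristic $2$ as well. By a \emph{quadratic space} we mean
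a finite dimensional vector space with a quadratic form $q$ whose polar
form $\ip{v}{v'}=q(v+v')-q(v)-q(v')$ is nondegenerate. If $V$, $W$ and
$E$ are quadratic spaces, a \emph{composition} is a bilinear map
$V\times W\to E$, written $(v,w)\mapsto vw$, such that
$q(vw)=q(v)q(w)$.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ with the following
property. If $V\times W\to E$ is a composition over any field, and
$\dim V=\dim W=n\ge n_0$, then $\dim E\ge(2+c)n$.
\end{theorem}

Taking hyperbolic spaces over a residue field, we get:

\begin{corollary}
Suppose that $2m\ge n_0$, and that
\[
\Bigl(\sum_{i=1}^m x_ix_{m+i}\Bigr)\Bigl(\sum_{j=1}^m y_jy_{m+j}\Bigr)
=f_1g_1+\cdots+f_Mg_M
\]
for bilinear forms $f_i(x,y)$ and $g_i(x,y)$ over a nonzero commutative
ring. Then $M\ge(2+c)m$.
\end{corollary}

We first prove the bound $(2-o(1))n$ in all characteristics, by a
geometric argument (Proposition \ref{prop:2n}), and then rule out the
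case of asymptotic equality. In that case there is an isotropic vector
$x\in V$ which annihilates a subspace $Y\subset W$ of unbounded
dimension, while $xW$ is nearly a Lagrangian of $E$. The elements of
$Y$ then behave like commuting operators. The main step is Proposition
\ref{prop:syz}, which shows that these operators have many syzygies.
The method does not give a superlinear bound, and we make no attempt to
estimate $c$.

\vspace{1ex}
The paper is arranged as follows.
In Section \ref{sec:kron} we estimate the dimension of $VY$ for a
subspace $Y$ of $W$.
In Section \ref{sec:deg} we use Chern classes to find the vector $x$.
In Section \ref{sec:crit} we prove the bound $(2-o(1))n$ and attach a
trilinear form to the compositions which come close to it.
In Section \ref{sec:syz} we construct the syzygies.
In Section \ref{sec:proof} we prove Theorem \ref{thm:main}.
The Appendix contains a lemma on multilinear forms which is used in
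Section \ref{sec:proof}. Apart from basic dimension theory and the
formal properties of Chern classes \cite[\S3.2]{Fulton}, the proofs are
self-contained.
\vspace{2ex}

\noindent
{\bf Notation.}
A composition remains one after extension of scalars, so all fields
will be algebraically closed. Polarizing $q(vw)=q(v)q(w)$ in both
variables gives
\begin{equation}\label{eq:H}
\ip{vw}{v'w'}+\ip{v'w}{vw'}=\ip{v}{v'}\,\ip{w}{w'}.
\end{equation}
For subspaces $U\subset V$ and $Y\subset W$, we write $UY$ for the span
of the products $uy$. For $x\in V$ we set $K_x=\{w\in W: xw=0\}$.

A subspace of a quadratic space is \emph{regular} if the polar form is
nondegenerate on it. A subspace of codimension $a$ has a radical of
dimension at most $a$, so it contains a regular subspace of codimension
at most $2a$ in the whole space. A subspace $T\subset E$ is
\emph{totally isotropic} if $q$ vanishes on it; in this case
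$T^\perp/T$ is a quadratic space of dimension $\dim E-2\dim T$. If
$q(x)=0$ then $xW$ is totally isotropic.

We will use the following standard fact twice. When $\Sigma$ is a
linear space it is due to Flanders \cite{Flanders}.

\begin{lemma}\label{lem:tangent}
Let $v\mapsto L_v$ be a linear map from a vector space $H$ to
$\Hom(A,B)$. Let $\Sigma\subset H$ be a reduced closed subvariety, and
let $x\in\Sigma$ be a point at which the rank of $L_x$ is maximal on
$\Sigma$. Then $L_v(\ker L_x)\subset\im L_x$ for every $v$ in the
Zariski tangent space $T_x\Sigma$.
\end{lemma}

\begin{proof}
Choose bases in which $L_x$ consists of an identity block of size
$\rho$, and zeros. For $i,j>\rho$, the minor obtained by bordering this
block with row $i$ and column $j$ vanishes on $\Sigma$. Its derivative
at $x$ in the direction $v$ is the $(i,j)$ entry of $L_v$.
\end{proof}

\section{The Kronecker modules of a composition}\label{sec:kron}

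A \emph{Kronecker module} over a vector space $Y$ is a pair
$P=(P_0,P_1)$ of finite dimensional vector spaces, with linear maps
$P_0\to P_1$ depending linearly on $y\in Y$. These modules form an
abelian category. The dual of $P$ is $P^*=(P_1^*,P_0^*)$, with the
transposed maps. The function
\[
\chi(P)=\dim P_0-\dim P_1
\]
is additive on exact sequences. The \emph{defect} of $P$ is the largest
value of $\chi$ on a submodule of $P$; compare \cite{FR}. We write
$\|P\|$ for the least number $a$ such that $\chi\le a$ on all
submodules of $P$ and $\chi\ge-a$ on all quotients of $P$. Thus
$\|P\|=0$ means that $P$ is semistable in the sense of King
\cite{King}.

\begin{lemma}\label{lem:norm}
We have $\|P^*\|=\|P\|$ and $\|P\oplus P'\|\le\|P\|+\|P'\|$. If $M$ is
the kernel of a morphism $P\to P'$, then $\|M\|\le2\|P\|+\|P'\|$.
\end{lemma}

\begin{proof}
Duality exchanges submodules and quotients, and changes the sign of
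$\chi$. A submodule of $P\oplus P'$ is an extension of a submodule of
$P'$ by a submodule of $P$, and similarly for quotients. This gives the
first two assertions. A submodule $M'$ of $M$ has $\chi(M')\le\|P\|$.
Since $P/M$ embeds in $P'$, we also have
\[
\chi(M/M')=\chi(P)-\chi(P/M)-\chi(M')\ge-2\|P\|-\|P'\|.\qedhere
\]
\end{proof}

Given a composition $V\times W\to E$, each subspace $Y\subset W$
defines a Kronecker module $(V,VY)$. Its defect is the maximum of
$\dim U-\dim UY$ over all subspaces $U\subset V$. The idea of the next
proof is that the form on $V$ nearly pairs the Harder--Narasimhan slope
$t$ of this module with the slopes $\ge1/t$.

\begin{proposition}\label{prop:expand}
For every $\eps$ with $0<\eps<1$ there is an integer $k(\eps)\ge1$,
independent of the field, with the following property. Let
$V\times W\to E$ be a composition with $r=\dim V>0$, let $Y\subset W$
have dimension at least $k(\eps)$, and let $\delta$ be the defect of
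$(V,VY)$. Then
\[
\dim VY\ \ge\ (1-\eps)\,r+\frac{\delta^2}{2r}.
\]
\end{proposition}

\begin{proof}
Put $\tau=\eps/5$, $\theta=1-\tau$ and $\eta=\tau^4/4$. Choose a
complete flag $0=Y_0\subset\cdots\subset Y_k=Y$, and for $t\ge0$ set
\[
f_i(t)=\max_{U\subset V}\ (t\dim U-\dim UY_i).
\]
Each $f_i$ is convex and piecewise linear, with slopes in $[0,r]$, and
\[
rt=f_0(t)\ge f_1(t)\ge\cdots\ge f_k(t)\ge0.
\]
Let $S\subset[0,1/\tau]$ be a finite set, depending only on $\eps$,
which comes within $\eta/2$ of every point of this interval. The sum of
the numbers $f_{i-1}(t)-f_i(t)$, over all $i$ and all $t\in S$, is at
most $|S|r/\tau$. We take $k(\eps)\ge2|S|/\tau\eta$. Then there is an
$i$ with $f_{i-1}-f_i\le\eta r/2$ on $S$, and hence
$f_{i-1}-f_i\le\eta r$ on $[0,1/\tau]$. Fix this $i$, and write
$f=f_i$, $Y^-=Y_{i-1}$ and $Y^+=Y_i$.

For each $t$, choose a subspace $U_t$ at which the maximum $f(t)$ is
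attained, and put $g(t)=\dim U_t$. Then $g=f'$ outside a finite set. If
$t\le1/\tau$ and $A\subset U_t$ is any subspace, we have
$t\dim A-\dim AY^-\le f(t)+\eta r$, that is,
\begin{equation}\label{eq:near}
\dim U_tY^+-\dim AY^-\ \le\ t\,(\dim U_t-\dim A)+\eta r.
\end{equation}

We claim that
\begin{equation}\label{eq:slopes}
g(\lambda)+g(\mu)\le r+\tau^2r
\quad\text{if }\ 0<\lambda,\mu\le1/\tau\ \text{ and }\
\lambda\mu=\theta.
\end{equation}
Choose $y\in Y^+$ and $z\in W$ with $\ip{z}{y}=1$ and $z\perp Y^-$.
Let $\rho$ and $\rho'$ be the ranks of the pairing
$(v,e)\mapsto\ip{vz}{e}$ on $U_\lambda\times U_\mu Y^+$ and on
$U_\mu\times U_\lambda Y^+$, respectively. The left kernel
$A\subset U_\lambda$ of the first pairing has codimension $\rho$. For
$v\in A$, $v'\in U_\mu$ and $y'\in Y^-$, equation \eqref{eq:H} gives
$\ip{v'z}{vy'}=-\ip{vz}{v'y'}=0$. Thus $AY^-$ lies in the right kernel
of the second pairing, and \eqref{eq:near} shows that
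$\rho'\le\lambda\rho+\eta r$. By symmetry $\rho\le\mu\rho'+\eta r$.
Since $1-\lambda\mu=\tau$, both $\rho$ and $\rho'$ are at most
$2\eta r/\tau^2=\tau^2r/2$. Now
\[
\ip{v}{v'}=\ip{vz}{v'y}+\ip{v'z}{vy}
\]
by \eqref{eq:H}, so the polar form of $V$ has rank at most
$\rho+\rho'\le\tau^2r$ on $U_\lambda\times U_\mu$. As it is
nondegenerate on $V$, this rank is at least $g(\lambda)+g(\mu)-r$. This
proves \eqref{eq:slopes}.

Taking $U=V$ in the definition of $f(1/\tau)$, and then using
\eqref{eq:slopes}, we get
\begin{align*}
\dim VY^+\ &\ge\ \frac r\tau-f(1/\tau)
 \ =\ r-\int_0^1g(t)\,dt+\int_1^{1/\tau}\bigl(r-g(\mu)\bigr)\,d\mu\\
&\ge\ r-\tau r-\int_0^1g(t)\,dt
 +\int_{\theta\tau}^{\theta}\frac{\theta}{t^2}\,g(t)\,dt.
\end{align*}
For $0<t\le\theta$ we have $\theta/t^2\ge1/t\ge2-t$. Hence the last
integral is at least $\int_0^1(2-t)g(t)\,dt-4\tau r$, and
\[
\dim VY\ \ge\ (1-5\tau)r+\int_0^1(1-t)g(t)\,dt
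\ =\ (1-\eps)r+\int_0^1f(t)\,dt.
\]
Finally, a subspace $U$ with $\dim U-\dim UY=\delta$ shows that
$f(t)\ge\delta-(1-t)r$ for $t\le1$. Since $f\ge0$ and
$0\le\delta\le r$, the integral of $f$ is at least $\delta^2/2r$.
\end{proof}

\begin{corollary}\label{cor:expand}
If $U\subset V$ has codimension $a$, and $\dim Y\ge k(\eps)$, then
$\dim UY\ge(1-\eps)\dim V-2a$.
\end{corollary}

\begin{proof}
We may assume that $2a<\dim V$. Apply Proposition \ref{prop:expand} to
a regular subspace of $U$ of dimension at least $\dim V-2a$.
\end{proof}

\begin{example}
It can happen that $\dim VY<\dim V$. Let $V=W=E$ be the algebra of
$2\times2$ matrices, with $q=\det$, and let $Y$ consist of the matrices
whose second column is zero. Then $VY=Y$ has dimension $2$.
\end{example}

\section{Degeneracy loci on the quadric}\label{sec:deg}

In this section, $V\times W\to E$ is a composition of spaces of
dimensions $r\ge2$, $s\ge1$ and $N$, and $Q\subset\P(V)$ is the quadric
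of isotropic lines. By \eqref{eq:H}, $\dim K_x\le s-1$ for every
$x\ne0$. The Chern class argument in the next lemma is of the kind used
for spaces of matrices of constant rank \cite{Westwick} and for monads
\cite{Floystad}.

\begin{lemma}\label{lem:chern}
Let $\Sigma\subset Q$ be an integral closed subvariety on which
$\dim K_x$ has the constant value $k$. Then
$\dim\Sigma\le N-2s+4k+1$.
\end{lemma}

\begin{proof}
The map $W\otimes\cO(-1)\to E\otimes\cO$ has constant rank on $\Sigma$.
Its kernel $\cK$ is a subbundle of rank $k$, and its image $\cT$ is a
totally isotropic subbundle of rank $s-k$. Thus $\cE=\cT^\perp/\cT$ is
a vector bundle of rank $m=N-2s+2k$. Put $h=c_1(\cO(1))$. Since
$(E\otimes\cO)/\cT^\perp\cong\cT^*$, the Whitney formula gives
\[
c(\cE)=c(\cT)^{-1}c(\cT^*)^{-1}=c(\cK\oplus\cK^*)\,(1-h^2)^{-s}.
\]
Let $D=\dim\Sigma$. Set
$p_i=\int_\Sigma c_{2i}(\cK\oplus\cK^*)\,h^{D-2i}$ if $2i\le D$, and
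$p_i=0$ otherwise. Consider the polynomial with rational coefficients
\[
H(t)=\sum_{i=0}^kp_i\binom{t-i+s-1}{s-1},
\]
which has degree at most $s-1$. Its $i$th term vanishes when $t-i$ is
one of $-1,\dots,-(s-1)$. As $k\le s-1$, it follows that
\[
H(j)=\int_\Sigma c_{2j}(\cE)\,h^{D-2j}\qquad\text{for }0\le2j\le D,
\]
and that $H$ vanishes at $-1,\dots,-(s-1-k)$. Since
$H(0)=\deg\Sigma\ne0$, the polynomial $H$ has at most $k$ positive
roots. But $H(j)=0$ for all integers $j$ with $m<2j\le D$. Therefore
$D\le m+2k+1$.
\end{proof}

\begin{proposition}\label{prop:point}
Put $e=\max(N-2s,0)$, and let $k\ge1$ be an integer with
$k(e+4k)\le r-2$. Then there are a vector $x\ne0$ with $q(x)=0$, and a
subspace $V_1\subset x^\perp$ of codimension at most $k(e+4k)+1$ in
$V$, such that
\[
\dim K_x\ge k\qquad\text{and}\qquad V_1K_x\subset xW.
\]
\end{proposition}

\begin{proof}
Let $Q_j\subset Q$ be the closed subset where $\dim K_x\ge j$. With the
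convention $\dim\emptyset=-1$, we claim that
\[
\dim Q_{j+1}\ge\dim Q_j-(e+4j+2).
\]
If not, cut $Q_j$ by $\dim Q_{j+1}+1$ general hyperplanes. The
intersection misses $Q_{j+1}$ and has a component of dimension at least
$e+4j+2$, contrary to Lemma \ref{lem:chern}.

It follows that $\dim Q_k\ge r-2-k(e+4k)\ge0$. Let $\Sigma\subset V$ be
the reduced cone over a component of $Q_k$ of largest dimension. Choose
$x\ne0$ in $\Sigma$ with $\dim xW$ maximal, and put $V_1=T_x\Sigma$.
Then $\dim V_1\ge\dim\Sigma\ge r-1-k(e+4k)$, and $V_1\subset x^\perp$
because $q$ vanishes on $\Sigma$. Lemma \ref{lem:tangent} gives
$V_1K_x\subset xW$.
\end{proof}

\section{The trilinear form of a critical sequence}\label{sec:crit}

By a \emph{critical sequence} we mean a sequence of compositions
$V\times W\to E$, each over its own field, together with a sequence of
integers $n\to\infty$, such that
\[
\dim V=n+o(n),\qquad\dim W=n+o(n),\qquad\dim E\le2n+o(n).
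\]
If Theorem \ref{thm:main} were false, there would be a critical
sequence. We suppress the index of the sequence from the notation, and
discard finitely many terms whenever it is convenient. Note that if
$a=o(n)$ then there are integers $k\to\infty$ with $ka=o(n)$ and
$k^2=o(n)$.

Given a critical sequence, the number $e$ in Proposition
\ref{prop:point} is $o(n)$. Choose $k\to\infty$ with $k(e+4k)=o(n)$,
and let $x$ and $V_1$ be as in that proposition.

\begin{proposition}\label{prop:2n}
In every critical sequence we have $\dim K_x=o(n)$ and
$\dim E=2n+o(n)$.
\end{proposition}

\begin{proof}
For each fixed $\eps$, Corollary \ref{cor:expand} gives
\[
\dim xW\ge\dim V_1K_x\ge(1-\eps)n-o(n).
\]
Hence $\dim xW=n+o(n)$ and $\dim K_x=o(n)$. Since $xW$ is totally
isotropic, $\dim E\ge2\dim xW$.
\end{proof}

From here to the end of Section \ref{sec:proof} we fix a critical
sequence, and make the following choices. Let $Y\subset K_x$ be a
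subspace of dimension $k$. Let $W'$ be a complement of
$K_x\cap Y^\perp$ in $Y^\perp\subset W$, and put
\[
T=xW'=xY^\perp.
\]
Then $W'$ has codimension $o(n)$ in $W$, and multiplication by $x$ is
an isomorphism $W'\cong T$. The space $T$ is totally isotropic, and
\begin{equation}\label{eq:lagr}
\dim T^\perp/T=o(n).
\end{equation}
Since $T$ has codimension at most $k$ in $xW$, the vectors $v\in V_1$
with $vY\subset T$ form a subspace of codimension at most $k^2$ in
$V_1$. Inside it, choose a regular subspace $V'$ of codimension $o(n)$
in $V$. For $y\in Y$ we define a linear map $\alpha_y:V'\to W'$ by
\[
x\,\alpha_y(v)=vy.
\]
This makes $P=(V',W')$ a Kronecker module over $Y$, isomorphic to
$(V',T)$. (The construction is reminiscent of the hidden bilinear maps
used by Lam \cite{Lam} and Yiu \cite{Yiu} over $\R$.)

\begin{lemma}\label{lem:balanced}
We have $\|P\|=o(n)$.
\end{lemma}

\begin{proof}
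Let $\delta$ be the defect of $P$, which is also that of $(V',V'Y)$.
For each fixed $\eps$, Proposition \ref{prop:expand} applied to
$V'\times W\to E$ gives
\[
\frac{\delta^2}{2\dim V'}\le\dim T-(1-\eps)\dim V'=\eps n+o(n).
\]
Hence $\delta=o(n)$. On a quotient of $P$ we have
$\chi\ge\chi(P)-\delta$, and $\chi(P)=o(n)$.
\end{proof}

Define a trilinear form $\beta$ on $V'\times W'\times W'$ by
\[
\beta(v,w,w')=\ip{vw}{xw'}.
\]
It records the product $vw$ modulo $T^\perp$.

\begin{lemma}\label{lem:beta}
For $u,v,z\in V'$, $w,w'\in W'$ and $y,y'\in Y$ we have:
\begin{enumerate}
\item[(i)] $\beta(v,w,w')=-\beta(v,w',w)$;
\item[(ii)] $\beta(v,\alpha_yu,w)=-\beta(u,\alpha_yv,w)$;
\item[(iii)] $\beta(z,\alpha_yu,\alpha_{y'}v)
=\beta(z,\alpha_{y'}u,\alpha_yv)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:H}, since $\ip{v}{x}=0$. Next,
$\beta(v,w,\alpha_yu)=\ip{vw}{uy}$. By \eqref{eq:H} this changes sign
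when $u$ and $v$ are exchanged, since $\ip{w}{y}=0$. Together with (i),
this gives (ii). By (i) and (ii), the expression
$\beta(z,\alpha_yu,\alpha_{y'}v)$ changes sign when $z$ is exchanged
with either $u$ or $v$. Hence it also changes sign when $u$ and $v$ are
exchanged. Applying (i) once more yields (iii).
\end{proof}

Part (iii) is the sense in which the elements of $Y$ commute. In order
to use it, we need to know that $\beta$ is nearly nondegenerate.

\begin{lemma}\label{lem:radical}
For any sequence of integers $m\to\infty$ there are
$z_1,\dots,z_m\in V'$ such that the space
\[
R=\{w\in W':\ \beta(z_i,w,W')=0\ \text{ for }i=1,\dots,m\}
\]
has dimension $o(n)$.
\end{lemma}

\begin{proof}
Put $R_0=W'$. Given $R_i$, choose $z_{i+1}\in V'$ so as to maximize the
rank of
\[
L_z:R_i\to W'^*,\qquad w\mapsto\beta(z,w,-),
\]
and let $R_{i+1}$ be the kernel of $L_{z_{i+1}}$. Thus $R=R_m$. For
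some $i<m$ the maximal rank is at most $(\dim W')/m=o(n)$. For this
$i$, Lemma \ref{lem:tangent} with $\Sigma=V'$ shows that every $L_z$
maps $R\subset R_{i+1}$ into the image of $L_{z_{i+1}}$. The
annihilator of this image in $W'$ contains a regular subspace $W''$ of
codimension $o(n)$ in $W$, and $\beta(V',R,W'')=0$.

By Lemma \ref{lem:beta}(i), $V'W''$ is orthogonal to the totally
isotropic space $xR$. Therefore the compositions
\[
V'\times W''\longrightarrow(xR)^\perp/xR
\]
form another critical sequence. Their targets have dimension
$\dim E-2\dim R$, so $\dim R=o(n)$ by Proposition \ref{prop:2n}.
\end{proof}

\section{Symmetric syzygies}\label{sec:syz}

Let $k_0=k(1/8)$ be the integer of Proposition \ref{prop:expand}. Fix
an integer $d\ge k_0$, independent of $n$, and a subspace
$Y_0\subset Y$ of dimension $d$.

If $u:Y_0^p\to V'$ is a symmetric $p$-linear map, we define
$\hat u:Y_0^{p+1}\to W'$ by
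\[
\hat u(y_0,y_1,\dots,y_p)=\alpha_{y_0}u(y_1,\dots,y_p).
\]
For $p=0,1,2$, let $C_p$ be the space of those $u$ for which $\hat u$
is also symmetric, and let $\hat C_p=\{\hat u:u\in C_p\}$. In
particular, $C_0=V'$.

If $C$ is a space of $p$-linear maps on $Y_0$, and $Y_1,\dots,Y_p$ are
subspaces of $Y_0$, we write $C(Y_1,\dots,Y_p)$ for the span of the
values of the elements of $C$ on $Y_1\times\cdots\times Y_p$.
Evaluating on bases, we see that for $C'\subset C$,
\begin{equation}\label{eq:span}
\dim C'(Y_1,\dots,Y_p)\ \ge\ \dim C(Y_1,\dots,Y_p)-d^p\dim C/C'.
\end{equation}

When $d$ is large, the linear systems defining $C_1$ and $C_2$ have
many more equations than unknowns. Nevertheless they have many
solutions.

\begin{proposition}\label{prop:syz}
For all subspaces $Y_1,Y_2\subset Y_0$ of dimension $k_0$, the spaces
\[
\hat C_1(Y_1,Y_2)\subset W\qquad\text{and}\qquad
C_2(Y_1,Y_2)\subset V
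\]
have dimension at least $\frac58n-o(n)$, uniformly in $Y_1$ and $Y_2$.
\end{proposition}

\begin{proof}
We first show that, for $p=1,2$ and uniformly in the subspaces $Y_i$,
\begin{equation}\label{eq:shift}
\dim C_p(Y_1,\dots,Y_p)\ \ge\ \dim\hat C_{p-1}(Y_1,\dots,Y_p)-o(n).
\end{equation}
By Lemma \ref{lem:balanced} we can choose $m\to\infty$ with
$m\|P\|=o(n)$. Let $z_1,\dots,z_m$ and $R$ be as in Lemma
\ref{lem:radical}. For $z\in V'$ and $y\in Y$, consider the maps
\[
V'\to W'^*,\ \ v\mapsto\beta(z,\alpha_yv,-),\qquad
W'\to V'^*,\ \ w\mapsto\beta(z,w,\alpha_y(-)).
\]
Lemma \ref{lem:beta}(iii) says precisely that they form a morphism
$\psi_{z,y}:P\to P^*$ of Kronecker modules over $Y$.

The symmetric $p$-linear maps from $Y_0$ to $V'$ and to $W'$ are the
two components of a Kronecker module $\widetilde P$ over $Y$, which is
a sum of at most $d^p$ copies of $P$. Let $M=(M_0,M_1)$ consist of the
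elements $u$, in either component, such that
\[
\psi_{z_i,y_0}\bigl(u(y_1,y_2,\dots,y_p)\bigr)
=\psi_{z_i,y_1}\bigl(u(y_0,y_2,\dots,y_p)\bigr)
\]
for $i=1,\dots,m$ and all $y_0,\dots,y_p\in Y_0$. Letting the $y_j$ run
over a basis, we see that $M$ is the kernel of a morphism from
$\widetilde P$ to a sum of $md^{p+1}$ copies of $P^*$. By Lemma
\ref{lem:norm}, $\|M\|=o(n)$.

Evaluation at a point of $Y_0^p$ is a morphism $M\to P$. Hence the pair
\[
\bigl(M_0(Y_1,\dots,Y_p),\ M_1(Y_1,\dots,Y_p)\bigr)
\]
is a quotient of a sum of at most $d^p$ copies of $M$, and so
\begin{equation}\label{eq:M}
\dim M_0(Y_1,\dots,Y_p)\ \ge\ \dim M_1(Y_1,\dots,Y_p)-d^p\|M\|.
\end{equation}
Now $M_0$ consists of those $u$ for which all the differences
\[
\alpha_{y_0}u(y_1,y_2,\dots,y_p)-\alpha_{y_1}u(y_0,y_2,\dots,y_p)
\]
lie in $R$, and $C_p$ consists of those for which they vanish. Thus
$C_p$ has codimension at most $d^{p+1}\dim R=o(n)$ in $M_0$. On the
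other hand, $M_1$ contains $\hat C_{p-1}$. Indeed, if $v\in C_{p-1}$
then $\hat v$ is symmetric, and
\[
\psi_{z,y_0}\bigl(\hat v(y_1,\dots,y_p)\bigr)
=\beta\bigl(z,\alpha_{y_1}v(y_2,\dots,y_p),\alpha_{y_0}(-)\bigr)
\]
is symmetric in $y_0$ and $y_1$ by Lemma \ref{lem:beta}(iii). Therefore
\eqref{eq:shift} follows from \eqref{eq:span} and \eqref{eq:M}.

Multiplication by $x$ identifies $\hat C_0(Y_2)$ with $V'Y_2$. By
Corollary \ref{cor:expand} and \eqref{eq:shift}, the space $U=C_1(Y_2)$
has dimension at least $\frac78n-o(n)$. Similarly,
$\hat C_1(Y_1,Y_2)$ is identified with $UY_1$. By Corollary
\ref{cor:expand}, its dimension is at least
\[
\tfrac78n-2\cdot\tfrac18n-o(n)=\tfrac58n-o(n).
\]
The same bound for $C_2(Y_1,Y_2)$ now follows from \eqref{eq:shift}.
\end{proof}

Syzygies give rise to relations among products, modulo $T^\perp$. Given
$u\in C_2$, $v\in C_1$, a pair $\by=(y^0,y^1)$ of vectors of $Y_0$, and
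$a,b\in Y_0$, set
\[
[u,v;\by;a,b]=u(y^0,a)\,\hat v(y^1,b)-u(y^1,a)\,\hat v(y^0,b)\ \in E.
\]

\begin{lemma}\label{lem:relation}
The vector $[u,v;\by;a,b]$ lies in $T^\perp$.
\end{lemma}

\begin{proof}
For $w\in W'$, its pairing with $xw$ is
\[
\beta\bigl(u(y^0,a),\alpha_{y^1}v(b),w\bigr)
-\beta\bigl(u(y^1,a),\alpha_{y^0}v(b),w\bigr).
\]
By Lemma \ref{lem:beta}(ii), this equals
$\beta\bigl(v(b),\ \hat u(y^0,y^1,a)-\hat u(y^1,y^0,a),\ w\bigr)$,
which is zero because $\hat u$ is symmetric.
\end{proof}

\section{The lower bound}\label{sec:proof}

Let $\gamma$ and $\gamma'$ be $p$-linear forms on a vector space. Their
\emph{alternating product} is the following $2p$-linear function of $p$
pairs of vectors $\by_i=(y_i^0,y_i^1)$:
\[
(\gamma\wedge\gamma')(\by_1,\dots,\by_p)=
\sum_{\sigma\in\{0,1\}^p}(-1)^{|\sigma|}\,
\gamma(y_1^{\sigma_1},\dots,y_p^{\sigma_p})\,
\gamma'(y_1^{\bar\sigma_1},\dots,y_p^{\bar\sigma_p}).
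\]
Here $|\sigma|=\sum\sigma_i$ and $\bar\sigma_i=1-\sigma_i$. We say that
a space $\Gamma$ of $p$-linear forms is \emph{$k$-full} if, for all
subspaces $Y_1,\dots,Y_p$ of dimension $k$, some element of $\Gamma$ is
nonzero on $Y_1\times\cdots\times Y_p$. Lemma \ref{lem:full} provides
an integer $d(p,k)$ such that, on a space of this dimension, any two
$k$-full spaces have a nonzero alternating product. From now on we take
$d=d(4,k_0)$ in Section \ref{sec:syz}.

For $u,u'\in C_2$ and $v,v'\in C_1$, define $4$-linear forms on $Y_0$
by
\begin{align*}
\gamma_{u,u'}(y_1,y_2,y_3,y_4)&=\ip{u(y_1,y_3)}{u'(y_2,y_4)},\\
\gamma'_{v,v'}(y_1,y_2,y_3,y_4)&=\ip{\hat v(y_1,y_4)}{\hat v'(y_2,y_3)}.
\end{align*}
The variables are arranged so that both terms on the left of
\eqref{eq:H} acquire small rank after alternation. In this respect the
next lemma resembles the displacement rank method of \cite{KKM}.

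\begin{lemma}\label{lem:rank}
For fixed $u,u'\in C_2$ and $\by_1,\dots,\by_4$, the bilinear form
\[
(v,v')\longmapsto
(\gamma_{u,u'}\wedge\gamma'_{v,v'})(\by_1,\dots,\by_4)
\]
on $C_1$ has rank at most $8\dim T^\perp/T$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:H} to each of the sixteen terms of the alternating
product, with the four vectors
\[
u(y_1^{\sigma_1},y_3^{\sigma_3}),\quad
u'(y_2^{\sigma_2},y_4^{\sigma_4}),\quad
\hat v(y_1^{\bar\sigma_1},y_4^{\bar\sigma_4}),\quad
\hat v'(y_2^{\bar\sigma_2},y_3^{\bar\sigma_3})
\]
in the roles of $v$, $v'$, $w$ and $w'$. In the first term of
\eqref{eq:H}, carry out the sums over $\sigma_1$ and $\sigma_2$. In the
second, carry out the sums over $\sigma_3$ and $\sigma_4$, using the
symmetry of $u$, $u'$, $\hat v$ and $\hat v'$. The result is
\begin{align*}
&\sum_{\sigma_3,\sigma_4}(-1)^{\sigma_3+\sigma_4}
\bigl\langle[u,v;\by_1;y_3^{\sigma_3},y_4^{\bar\sigma_4}],\
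[u',v';\by_2;y_4^{\sigma_4},y_3^{\bar\sigma_3}]\bigr\rangle\\
+&\sum_{\sigma_1,\sigma_2}(-1)^{\sigma_1+\sigma_2}
\bigl\langle[u',v;\by_4;y_2^{\sigma_2},y_1^{\bar\sigma_1}],\
[u,v';\by_3;y_1^{\sigma_1},y_2^{\bar\sigma_2}]\bigr\rangle.
\end{align*}
By Lemma \ref{lem:relation}, each of these eight terms pairs a linear
function of $v$ with a linear function of $v'$, both with values in
$T^\perp$. The polar form has rank $\dim T^\perp/T$ on $T^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We must derive a contradiction from our critical sequence. Let $\Gamma$
be the span of the forms $\gamma_{u,u'}$; it is spanned by at most
$d^4$ of them. Apply Lemma \ref{lem:rank} to these, letting the eight
vectors $y_i^j$ run over a basis of $Y_0$. We obtain at most $d^{12}$
bilinear forms on $C_1$. By \eqref{eq:lagr}, the intersection $C'$ of
their left kernels has codimension $o(n)$ in $C_1$. Let $\Gamma'$ be
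the span of the $\gamma'_{v,v'}$ with $v,v'\in C'$. By construction,
\begin{equation}\label{eq:zero}
\gamma\wedge\gamma'=0\qquad
\text{for all }\gamma\in\Gamma\text{ and }\gamma'\in\Gamma'.
\end{equation}

Put $\hat C'=\{\hat v:v\in C'\}$, and let $Y_1,\dots,Y_4\subset Y_0$
have dimension $k_0$. By Proposition \ref{prop:syz} and
\eqref{eq:span}, each of the spaces
\[
C_2(Y_1,Y_3),\ C_2(Y_2,Y_4)\subset V,\qquad
\hat C'(Y_1,Y_4),\ \hat C'(Y_2,Y_3)\subset W
\]
has dimension at least $\frac58n-o(n)$, uniformly in the $Y_i$. Two
subspaces of a quadratic space cannot be orthogonal if each has more
than half its dimension. Hence $\Gamma$ and $\Gamma'$ are both
$k_0$-full once $n$ is large. Since $\dim Y_0=d(4,k_0)$, equation
\eqref{eq:zero} contradicts Lemma \ref{lem:full}.
\end{proof}

Theorem \ref{thm:sos} is the case in which the three quadratic forms
are sums of squares.

\begin{remark}
One cannot merely assume that $\dim V$ and $\dim W$ are both large, and
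take $n$ to be the larger of the two. The Hurwitz--Radon formulas
\cite[Ch.\,1]{Shapiro} have $\dim E=\dim W$ and arbitrarily large
$\dim V$. The assumption that the two dimensions are close enters our
proof in Proposition \ref{prop:2n} and Lemma \ref{lem:balanced}.
\end{remark}

\appendix
\section{Alternating products of multilinear forms}

This appendix proves the lemma quoted in Section \ref{sec:proof}, where
alternating products and $k$-full spaces were defined. A $0$-linear
form is a scalar, and a space of $0$-linear forms is $k$-full if it is
nonzero.

\begin{lemma}\label{lem:full}
For all $p\ge0$ and $k\ge1$ there is an integer $d(p,k)\ge k$,
independent of the field, with the following property. If $\Gamma$ and
$\Gamma'$ are $k$-full spaces of $p$-linear forms on a space $Y$ of
dimension $d(p,k)$, then $\gamma\wedge\gamma'\ne0$ for some
$\gamma\in\Gamma$ and $\gamma'\in\Gamma'$.
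\end{lemma}

\begin{proof}
We use induction on $p$, starting with $d(0,k)=k$. For $p\ge1$ put
\[
d'=d(p-1,k),\qquad D=(d')^{p-1},\qquad d(p,k)=\max(d',\,D^2+k).
\]
Choose $Y'\subset Y$ of dimension $d'$. If $\gamma$ is a $p$-linear
form on $Y$ and $y\in Y$, let $\gamma_y$ be the $(p-1)$-linear form on
$Y'$ obtained by putting $y$ in the last place. These forms lie in a
space of dimension $D$. For a subspace $S\subset Y$, let $\Gamma_S$ be
the span of the $\gamma_y$ with $\gamma\in\Gamma$ and $y\in S$, and
define $\Gamma'_S$ in the same way.

Start with $S=Y$. As long as $S$ has a subspace $S'$ of codimension at
most $D$ with $\Gamma'_{S'}\ne\Gamma'_S$, replace $S$ by $S'$. This can
happen at most $D$ times, so the final $S$ has dimension at least $k$.
Hence $\Gamma_Y$ and $\Gamma'_S$ are $k$-full spaces of forms on $Y'$.
By induction, there are $\gamma\in\Gamma$ and $y\in Y$ such that
$\gamma_y\wedge\Gamma'_S\ne0$.

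The subspace $S'=\{y'\in S:\gamma_{y'}=0\}$ has codimension at most $D$
in $S$, so $\Gamma'_{S'}=\Gamma'_S$. Thus there are $\gamma'\in\Gamma'$
and $y'\in S'$ with $\gamma_y\wedge\gamma'_{y'}\ne0$. If we take the
last pair to be $(y,y')$, and the other pairs in $Y'$, then
$\gamma\wedge\gamma'$ becomes
\[
\gamma_y\wedge\gamma'_{y'}-\gamma_{y'}\wedge\gamma'_y
=\gamma_y\wedge\gamma'_{y'}\ne0.\qedhere
\]
\end{proof}

\end{document}
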